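\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\title{Large deviations of coagulation processes beyond gelation: a dark-matter approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\def\N{\mathbb N}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\M{\mathcal M}
\def\Q{\mathcal Q}
\def\C{\mathcal C}
\def\Ent{\mathcal H}
\def\eps{\varepsilon}
\def\Kb{\overline K}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}
\maketitle

\begin{abstract}
We prove the full dynamical large-deviation principle for the Marcus--Lushnikov process and for a general class of cluster coagulation processes, on arbitrary time intervals and hence beyond gelation. The rate functional is the sum of a coagulation entropy and a decay entropy, where the latter describes absorption by the gel. In this generality the lower bound was known only near unique solutions of a tilted equation. We obtain it for all paths by letting a vanishing fraction of the clusters decay into dark matter, which remains in the system and coagulates without control.
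\end{abstract}

\section{Introduction}

\subsection{On the fluctuations of gelling systems}

In the Marcus--Lushnikov process \cite{Marcus,Lushnikov}, $N$ particles of unit mass combine into clusters, and two clusters of masses $i$ and $j$ merge at rate $K(i,j)/N$. This is the standard microscopic model for Smoluchowski's coagulation equation \cite{Aldous}. For $K(i,j)=ij$ it describes the components of a growing Erd\H{o}s--R\'enyi graph. If $K$ grows fast enough, part of the mass escapes in finite time to clusters whose size diverges with $N$; this part is called the \emph{gel}. The typical behaviour is described by the equations of Smoluchowski and Flory \cite{Jeon,Norris99,Norris00,FG,AIM}.

What is the probability of an atypical evolution? Here the gel cannot be avoided by taking a mild kernel or a short time, since even for constant $K$ a macroscopic cluster can be formed at once at finite exponential cost. Any complete answer must therefore deal with gelation. In this paper we give such an answer, using a device that Peletier, Renger and Veneroni \cite{PRV} introduced for diffusion with decay.

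The rest of the introduction explains the result in the classical setting and compares it with earlier work. Section~\ref{sec:background} contains the assumptions and the tools. Sections~\ref{sec:decay} and~\ref{sec:gel} contain the general results and their proofs, and Section~\ref{sec:discussion} discusses their scope. A standard law of large numbers is proved in the Appendix.

\subsection{Rate functionals}

All rate functionals below are built from the function
\[
h(a|b):=a\log\frac ab-a+b,\qquad a,b\ge0,
\]
with $h(0|b)=b$ and $h(a|0)=\infty$ for $a>0$. Let $c_k(t)$ be the number of clusters of mass $k$, divided by $N$.

\paragraph{Example 1: decay.} Suppose that clusters of mass $i$ disappear independently at rate $\gamma_i$. To observe a flux $A_i$ in place of the typical flux $\gamma_ic_i$ costs $h(A_i|\gamma_ic_i)$ per unit time. This is the continuous-time form of the decay functional in \cite{PRV}.

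\paragraph{Example 2: finitely many masses.} If only finitely many masses can occur, coagulation is a chemical reaction network. A flux $J_{ij}=J_{ji}$ of mergers then costs $\frac12\sum_{i,j}h(J_{ij}|K(i,j)c_ic_j)$ per unit time \cite{PR}.

\paragraph{Synthesis of examples 1 and 2.} Suppose that $\ell(i):=\lim_{j\to\infty}K(i,j)/j$ exists. A gel of mass $g=1-\sum_kkc_k$ then absorbs each cluster of mass $i$ at rate $\ell(i)g$, however the gel is divided into clusters. To the finite clusters this looks like decay. The natural candidate for the rate functional is therefore
\begin{equation}\label{eq:intro-rate}
\mathcal I(c):=\inf_{J,A}\int_0^T\Bigl[\frac12\sum_{i,j}h\bigl(J_{ij}\big|K(i,j)c_ic_j\bigr)+\sum_ih\bigl(A_i\big|\ell(i)\,g\,c_i\bigr)\Bigr]dt,
\end{equation}
where the infimum runs over all non-negative fluxes, with $J$ symmetric, such that
\[
\dot c_k=\frac12\sum_{i+j=k}J_{ij}-\sum_jJ_{kj}-A_k,\qquad c_k(0)=\mathbf 1_{\{k=1\}}.
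\]

\subsection{From microscopic model to large deviations}

The following statement is a special case of Theorem~\ref{th:path}.

\begin{theo}\label{th:intro}
Let $K:\N^2\to[0,\infty)$ be symmetric with $K(i,j)\le Cij$, and assume that $\ell(i)$ exists for all $i$. If $\ell\not\equiv0$, assume also that $\inf K>0$. Then for every $T>0$ the Marcus--Lushnikov process satisfies the large-deviation principle with speed $N$ and good rate functional \eqref{eq:intro-rate}, in the Skorokhod space of paths in $\{c\ge0:\sum kc_k\le1\}$ with the product topology.
\end{theo}

This covers the constant, additive, multiplicative, Brownian and shear kernels, as well as $(ij)^a$ and $i^aj+ij^a$ for $0\le a\le1$.

For the multiplicative kernel, a large-deviation principle at a fixed time was proved by Andreis, K\"onig and Patterson \cite{AKP}, and it was extended to inhomogeneous random graphs in \cite{AKLP1}. For general spatial kernels, Andreis, K\"onig, Langhammer and Patterson \cite{AKLP2} obtain a principle for coagulation histories under a conditioning that rules out large clusters. Pathwise bounds for a class of jump systems that includes coagulation are due to Sun \cite{Sun}.

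The closest work is that of Shi and Sun \cite{ShiSun}, on cluster coagulation with gelation. They prove an upper bound for closed sets, and a lower bound near paths that are the unique solution of a tilted Flory equation. They point out that, in the absence of a general uniqueness theorem, this falls short of a full principle. Such a restriction need not be a mere technicality: for Kac's collision model the predicted rate functional is known to be wrong outside the restricted class \cite{Heydecker,BBBC}.

In fact uniqueness fails for paths of finite cost. Take $K(i,j)=ij$, $J\equiv0$, and
\begin{equation}\label{eq:example}
c_1=1-g,\qquad g(t)=\frac t{2T},\qquad A_1=\dot g .
\end{equation}
The cost is finite, because $\log t$ is integrable at zero. The tilted equation reads $\dot g=a(t)g(1-g)$, with $a(t)\sim1/t$ as $t\to0$, and it is also solved by $g\equiv0$.

\subsection{From decay to dark matter}

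In \cite{PRV} a decayed particle is not removed. It is relabelled as \emph{dark matter} and keeps its original dynamics. The conservation law is thereby restored, and the rate functional splits into a part for the motion and a part for the decay.

We use this construction as a control strategy. Every cluster receives a label, normal or dark, and we let normal clusters decay at a rate of our choice. Since a label has no physical meaning, this costs nothing. If the target path asks for a merger that is too fast or too large, we let the clusters involved decay instead. The normal clusters then form a closed system with bounded rates, for which uniqueness is elementary.

The dark clusters keep merging with each other at their natural rates, which again costs nothing. They will be few in number, but they may carry macroscopic mass, and by the conservation law they act on the normal clusters exactly as the gel should.

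\subsection{Overview of this work}

The argument has two parts. The first is deterministic: Theorem~\ref{th:prune} approximates every path of finite cost (after a small gel has been added) by solutions of a coagulation equation with bounded rates and a small extra decay. It is related to the truncation scheme of Norris \cite{Norris99}, in which discarded clusters are also accounted for by an additional loss term.

The second part is probabilistic. We realise the approximation in the particle system, after creating a small seed of gel to allow for paths such as \eqref{eq:example}. The upper bound follows from the usual exponential martingale. The outcome is the large-deviation principle for the fluxes, Theorem~\ref{th:flux}, and for the paths, Theorem~\ref{th:path}.

\section{Background}\label{sec:background}

\subsection{Clusters and kernels}

We write $\pair f\mu=\int f\,d\mu$, and $\|\cdot\|$ for the total variation norm of a measure. Let $E$ be a metric space of cluster types. Let $m:E\to[1,\infty)$ be a continuous mass function whose sublevel sets $E_L:=\{m\le L\}$ are compact. A coagulation kernel is a family of finite measures $K(x,y,dz)=K(y,x,dz)$ on $E$, and we put $\Kb(x,y):=K(x,y,E)$. We assume the following, for some constant $C_0$.

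\begin{itemize}
\item[(A1)] The map $(x,y)\mapsto K(x,y,\cdot)$ is narrowly continuous, $\Kb(x,y)\le C_0m(x)m(y)$, and $m(z)=m(x)+m(y)$ for $K(x,y,\cdot)$-a.e.\ $z$.
\item[(A2)] There is a continuous function $\phi$ with $0\le\phi(x,y)\le C_0m(x)m(y)$, such that $\phi(z,\cdot)=\phi(x,\cdot)+\phi(y,\cdot)$ for $K(x,y,\cdot)$-a.e.\ $z$, and such that for each $L$
\[
\sup_{y\in E_L}\frac{|\Kb(x,y)-\phi(x,y)|}{m(x)}\to0\qquad\text{as }m(x)\to\infty.
\]
\item[(A3)] Either $\phi\equiv0$, or $\Kb(x,y)\ge\exp\bigl(-C_0(m(x)+m(y))^\theta\bigr)$ for some $\theta\in[0,1)$.
\end{itemize}

The model is that of \cite{Norris00}, and the description of the gel by a conserved quantity $\phi$ follows \cite{AIM}. We call $\phi(x,\cdot)$ the \emph{charge} of $x$. By (A2), for all $L,\delta>0$ there is a constant $C_{L,\delta}$ with
\begin{equation}\label{eq:Kphi}
|\Kb(x,y)-\phi(x,y)|\le\delta m(x)+C_{L,\delta}\qquad\text{for }x\in E,\ y\in E_L.
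\end{equation}

In Theorem~\ref{th:intro} we have $E=\N$, $m(x)=x$ and $\phi(x,y)=x\ell(y)$. Two further examples use a compact space $S$ of positions. One is $E=S\times\N$, with $\Kb\le C(m(x)m(y))^a$ for some $a<1$ and any continuous rule for placing the new cluster; here $\phi=0$. The other consists of finite point configurations in $S$, with $z=x+y$ and $\Kb=\phi=\iint\kappa\,dx\,dy$ for a continuous symmetric $\kappa>0$. It describes inhomogeneous random graphs.

The initial configurations are deterministic. Their empirical measures $\bar\mu^N=N^{-1}\sum_i\delta_{x_i}$ satisfy
\[
\bar\mu^N\to\bar\mu\ne0\ \text{ narrowly},\qquad\pair m{\bar\mu^N}\to\pair m{\bar\mu}<\infty.
\]
Put $M:=\sup_N\pair m{\bar\mu^N}$ and $\M:=\{\mu\ge0:\pair m\mu\le M\}$. This set is narrowly compact, and convergence in $\M$ implies convergence of $\pair f\mu$ for all continuous $f$ with $f/m\to0$ at infinity.

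The total charges $\Phi^N(y):=\pair{\phi(\cdot,y)}{\bar\mu^N}$ converge locally uniformly to $\Phi(y):=\pair{\phi(\cdot,y)}{\bar\mu}$, and $\Phi\le C_0Mm$. When the finite clusters have distribution $\mu$, the gel absorbs a cluster $y$ at rate
\[
\gamma[\mu](y):=\Phi(y)-\pair{\phi(\cdot,y)}\mu.
\]

\subsection{Relative entropy}

For finite measures let $\Ent(Q|R):=\int h(dQ/dR\,|\,1)\,dR$ if $Q\ll R$, and $\Ent(Q|R):=\infty$ otherwise. We use three standard facts; see e.g.\ \cite{DZ} and \cite[App.~1]{KL}. First, on a locally compact separable metric space,
\begin{equation}\label{eq:dual}
\Ent(Q|R)=\sup_{f\in C_c}\bigl\{\pair fQ-\pair{e^f-1}R\bigr\}.
\end{equation}
Secondly, for probability measures and an event $\mathcal A$ with $\tilde\P(\mathcal A)>0$,
\begin{equation}\label{eq:entineq}
\log\P(\mathcal A)\ge-\frac{\Ent(\tilde\P|\P)+\log2}{\tilde\P(\mathcal A)}.
\end{equation}
Thirdly, let $\P$ and $\tilde\P$ be the laws of two jump processes with the same initial state and with bounded jump kernels $r_t$ and $\tilde r_t$, where $d\tilde r_t/dr_t$ is bounded. Then Girsanov's formula gives
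\begin{equation}\label{eq:girsanov}
\Ent(\tilde\P|\P)=\tilde\E\int_0^T\Ent(\tilde r_t|r_t)\,dt.
\end{equation}

\subsection{Large deviations}\label{sec:ldp}

Let $Q^N$ be random variables in a compact metric space, and let $B_r(Q)$ denote an open ball. Suppose that for every $Q$
\begin{align}
\lim_{r\to0}\limsup_{N\to\infty}\frac1N\log\P(Q^N\in B_r(Q))&\le-I(Q),\label{eq:UB}\\
\lim_{r\to0}\liminf_{N\to\infty}\frac1N\log\P(Q^N\in B_r(Q))&\ge-I(Q).\label{eq:LB}
\end{align}
Then $I$ is lower semicontinuous, and $Q^N$ satisfies the large-deviation principle with speed $N$ and good rate functional $I$ \cite[Th.~4.1.11]{DZ}.

\section{Coagulation with decay}\label{sec:decay}

This section deals with the normal matter alone. We introduce a controlled equation and its particle system, and then show that bounded continuous controls suffice if a small extra decay is allowed.

\subsection{Microscopic model}

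Let $q\ge0$ be a function on $[0,T]\times E^3$ that is symmetric in $(x,y)$, and let $\mu=(\mu_t)$ be a path in $\M$. The flux, the gain term and the loss rate are
\begin{align*}
J[q,\mu](dt\,dx\,dy\,dz)&:=\tfrac12\,q(t,x,y,z)\,K(x,y,dz)\,\mu_t(dx)\,\mu_t(dy)\,dt,\\
G_t[q,\mu](dz)&:=\tfrac12\iint q(t,x,y,z)\,K(x,y,dz)\,\mu_t(dx)\,\mu_t(dy),\\
\Lambda_t[q,\mu](x)&:=\iint q(t,x,y,z)\,K(x,y,dz)\,\mu_t(dy).
\end{align*}
We also write $\mu$ for the measure $\mu_t(dx)\,dt$ on $[0,T]\times E$.

\begin{defn}
A triple $(\mu,q,\alpha)$, with $\alpha\ge0$ a function on $[0,T]\times E$, is a \emph{solution} if the measures $J[q,\mu]$ and $\alpha\mu$ are finite and
\begin{equation}\label{eq:controlled}
\partial_t\mu=G[q,\mu]-\bigl(\Lambda[q,\mu]+\alpha\bigr)\mu
\end{equation}
holds in time-integrated form. If $\gamma[\mu_t]\ge0$ for all $t$, its \emph{cost} is
\[
\C(\mu,q,\alpha):=\int h(q|1)\,dJ[1,\mu]+\int h(\alpha|\gamma[\mu])\,d\mu.
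\]
We call $q$ \emph{regular} if it is bounded and continuous, and vanishes when $m(z)$ is large.
\end{defn}

The choice $q=1$, $\alpha=\gamma[\mu]$ gives Flory's equation, which is Smoluchowski's equation when $\phi\equiv0$. Every solution satisfies the number balance
\begin{equation}\label{eq:number}
\|\mu_T\|=\|\mu_0\|-\|J[q,\mu]\|-\|\alpha\mu\|.
\end{equation}

Let $q$ be regular and let $\alpha,\beta\ge0$ be bounded and continuous. Consider a particle system in which each pair $x,y$ merges into $z$ at rate $N^{-1}q\,K(x,y,dz)$, and each cluster is removed by two independent mechanisms, at rates $\alpha$ and $\beta$. Let $\nu^N_t\in\M$ be its empirical measure.

\begin{lem}\label{lem:LLN}
Suppose that $\nu_0^N\to\nu_0$ narrowly and $\pair m{\nu^N_0}\to\pair m{\nu_0}$. Then there is a unique solution $(\nu,q,\alpha+\beta)$ starting from $\nu_0$, and $\nu^N_t\to\nu_t$ uniformly in $t$, in probability. The empirical measures of the mergers and of the two kinds of removal converge in probability to $J[q,\nu]$, $\alpha\nu$ and $\beta\nu$. The function $m$ is uniformly integrable with respect to all $\nu^N_t$.
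\end{lem}

The proof is in the Appendix.

\subsection{From finite cost to regular controls}

\begin{theo}\label{th:prune}
Let $(\mu,q,\alpha)$ be a solution of finite cost, and suppose that $\gamma_t:=\gamma[\mu_t]\ge\eps\Phi$ for some $\eps>0$ and all $t$. Then there are solutions $(\nu^n,q_n,\alpha_n+\beta_n)$ with $\nu^n_0=\mu_0$, where $q_n$ is regular, $\alpha_n,\beta_n\ge0$ are bounded and continuous, and $\alpha_n$ has compact support in $[0,T]\times\{\Phi>0\}$, such that as $n\to\infty$:
\begin{enumerate}
\item[(i)] $\sup_t\|\nu^n_t-\mu_t\|\to0$ and $\int_0^T\pair m{|\nu^n_t-\mu_t|}\,dt\to0$;
\item[(ii)] $J[q_n,\nu^n]\to J[q,\mu]$, $\ \alpha_n\nu^n\to\alpha\mu$ and $\beta_n\nu^n\to0$ in total variation;
\item[(iii)] $\displaystyle\limsup_{n\to\infty}\Bigl\{\int h(q_n|1)\,dJ[1,\nu^n]+\int h(\alpha_n|\gamma)\,d\nu^n\Bigr\}\le\C(\mu,q,\alpha)$.
\end{enumerate}
\end{theo}

Simply truncating $q$ is not enough, because the Lipschitz constant of the truncated equation may grow much faster than the truncation error decays. The extra decay $\beta_n$ will be chosen so that every cluster is lost at almost the same total rate as in the target path. An omitted merger then affects only heavier clusters, and we can argue by induction on the mass.

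\begin{proof}
\textbf{Step I -- Choice of the controls.} Put $\lambda:=\Lambda[q,\mu]+\alpha\in L^1(\mu)$ and $R_0:=J[1,\mu]$, which is finite by (A1). Define
\begin{gather}
U_n:=\{m<n,\ \Phi>1/n\},\label{eq:Un}\\
\hat q_n:=\min(q,n)\mathbf 1_{\{m(z)\le n\}},\qquad\hat\alpha_n:=\min(\alpha,n)\mathbf 1_{U_n}.\notag
\end{gather}
Since the cost is finite and $\gamma\le\Phi$, we have $\alpha=0$ $\mu$-a.e.\ on $\{\Phi=0\}$. By convexity, $h(\hat q_n|1)\le1+h(q|1)$ and $h(\hat\alpha_n|\gamma)\le\gamma+h(\alpha|\gamma)$. By dominated convergence, $\hat q_n\to q$ in $L^1(R_0)$, $\hat\alpha_n\to\alpha$ in $L^1(\mu)$, and the corresponding cost integrals converge.

Given $\delta_n>0$, choose continuous functions $q_n$ and $\alpha_n$ with values in $[0,n]$, where $q_n$ is symmetric and vanishes for $m(z)\ge n+1$, and $\alpha_n$ has compact support in $[0,T]\times U_{n+1}$. Choose also a bounded continuous $\lambda_n\ge0$, in such a way that
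\begin{equation}\label{eq:tolerance}
\|q_n-\hat q_n\|_{L^1(R_0)}+\|\alpha_n-\hat\alpha_n\|_{L^1(\mu)}+\|\lambda_n-\lambda\|_{L^1(\mu)}\le\delta_n.
\end{equation}
Below, $C_n$ denotes constants that depend on $n$ but not on $\delta_n$ or $\lambda_n$. We take $\delta_n$ so small that each of the finitely many expressions $C_n\delta_n$ tends to zero.

On $U_{n+1}$ the function $\gamma$ is bounded away from $0$ and $\infty$, and $h$ is uniformly continuous on compact subsets of $[0,\infty)\times(0,\infty)$. Decreasing $\delta_n$ if necessary, we therefore also have
\begin{equation}\label{eq:cost-on-mu}
\int h(q_n|1)\,dR_0+\int h(\alpha_n|\gamma)\,d\mu\to\C(\mu,q,\alpha).
\end{equation}

\textbf{Step II -- The approximating path.} Set $\omega_1:=\mu_0$ and
\[
\omega_{k+1}:=\omega_k+\iint\frac{K(x,y,\cdot)}{1+\Kb(x,y)}\,\omega_k(dx)\,\omega_k(dy).
\]
Let $\omega$ be a finite measure obtained as a combination of all $\omega_k$ with positive coefficients. The gain term preserves absolute continuity with respect to $\omega$. Moreover, since $m\ge1$,
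\begin{equation}\label{eq:triangular}
\text{the gain term on $E_{k+1}$ involves only clusters in $E_k$.}
\end{equation}
As $E_0=\emptyset$, induction on $k$ shows that $\mu_t\ll\omega$. We identify measures with their $\omega$-densities. By Fubini's theorem, \eqref{eq:controlled} then holds at $\omega$-almost every point as an equation for an absolutely continuous function of time.

Let $\nu=\nu^n$ solve
\begin{equation}\label{eq:nu}
\partial_t\nu=G[q_n,\nu]-\tilde\lambda\nu,\qquad\tilde\lambda:=\max\bigl(\lambda_n,\ \Lambda[q_n,\nu]+\alpha_n\bigr),\qquad\nu_0=\mu_0.
\end{equation}
Since $\int q_n\,K(x,y,dz)\le C_n$, the right-hand side is locally Lipschitz in $L^1(\omega)$. The equation preserves positivity and increases neither $\|\nu_t\|$ nor $\pair m{\nu_t}$, so the solution is global. The function
\[
\beta_n:=\tilde\lambda-\Lambda[q_n,\nu]-\alpha_n
\]
is non-negative, bounded and continuous, and $(\nu,q_n,\alpha_n+\beta_n)$ is a solution. Write $J_n:=J[q_n,\nu]$ and $J:=J[q,\mu]$.

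\textbf{Step III -- The excess is small.} Let $u(t):=\|(\nu_t-\mu_t)^+\|$. Since $q\ge\hat q_n$ and $\tilde\lambda\ge\lambda_n$, on the set $\{\nu>\mu\}$ we have
\[
\partial_t(\nu-\mu)\le\bigl(G[q_n,\nu]-G[q_n,\mu]\bigr)^++G\bigl[|q_n-\hat q_n|,\mu\bigr]+|\lambda-\lambda_n|\,\mu.
\]
We use the inequality
\begin{equation}\label{eq:tensor}
\nu_t\otimes\nu_t\le\mu_t\otimes\mu_t+(\nu_t-\mu_t)^+\otimes\nu_t+\mu_t\otimes(\nu_t-\mu_t)^+.
\end{equation}
Together with \eqref{eq:tolerance} it gives $u(t)\le C_n\int_0^tu\,ds+\delta_n$. By Gronwall's lemma and once more \eqref{eq:tensor},
\begin{equation}\label{eq:excess}
\sup_tu(t)\le C_n\delta_n,\qquad\|(J_n-J)^+\|\le C_n\delta_n.
\end{equation}
Since $\Lambda[\hat q_n,\mu]+\hat\alpha_n\le\lambda$, we also have
\[
(\tilde\lambda-\lambda)^+\le|\lambda_n-\lambda|+\Lambda\bigl[|q_n-\hat q_n|,\mu\bigr]+|\alpha_n-\hat\alpha_n|+C_nu,
\]
and hence
\begin{equation}\label{eq:loss}
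\|(\tilde\lambda-\lambda)^+\|_{L^1(\mu)}\le C_n\delta_n.
\end{equation}
Equation \eqref{eq:nu} has no gain term outside $E_{n+1}$. Therefore
\begin{equation}\label{eq:excess-mass}
\sup_t\pair m{(\nu_t-\mu_t)^+}\le(n+1)\sup_tu(t)+\pair{m\mathbf 1_{\{m>n+1\}}}{\mu_0}\to0.
\end{equation}

\textbf{Step IV -- The deficit vanishes.} On the set $\{\mu>\nu\}$ we have
\[
\partial_t(\mu-\nu)\le G[q,\mu]-G[q_n,\nu]+(\tilde\lambda-\lambda)^+\mu.
\]
Write $\min(\nu^n,\mu)=p_n\mu$ with $0\le p_n\le1$, so that $J_n\ge q_n\,p_n(t,x)\,p_n(t,y)\,R_0$. With \eqref{eq:loss} we find
\begin{equation}\label{eq:deficit}
\sup_t(\mu_t-\nu^n_t)^+(E_{k+1})\le\int_{\{m(z)\le k+1\}}\bigl(q-q_n\,p_n(t,x)\,p_n(t,y)\bigr)^+dR_0+C_n\delta_n.
\end{equation}

Suppose that $\sup_t(\mu_t-\nu^n_t)^+(E_k)\to0$, which is trivially true for $k=0$. Then $p_n\to1$ in $\mu$-measure on $[0,T]\times E_k$. The $(t,x)$- and $(t,y)$-marginals of the finite measure $R_0$ are absolutely continuous with respect to $\mu$. By \eqref{eq:triangular}, the integrand in \eqref{eq:deficit} therefore tends to zero in $R_0$-measure. It is dominated by $q$, so the integral tends to zero. This proves the supposition for $k+1$, and thus for all $k$.

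Since $\mu_t(E\setminus E_k)\le M/k$ and $J$ is finite, it follows that
\[
\sup_t\|(\mu_t-\nu^n_t)^+\|\to0,\qquad\|(J-J_n)^+\|\to0.
\]

\textbf{Step V -- Conclusion.} For each $t$, Step IV and the integrability of $m$ with respect to $\mu_t$ give $\pair m{(\mu_t-\nu^n_t)^+}\to0$. This quantity is bounded by $M$. With \eqref{eq:excess} and \eqref{eq:excess-mass} we obtain (i), and also $J_n\to J$.

Next, $\alpha_n\nu^n=\alpha_np_n\mu+\alpha_n(\nu^n-\mu)^+$. The first term converges to $\alpha\mu$, and the second has norm at most $C_n\delta_n$. Subtracting the number balances \eqref{eq:number} for $\mu$ and $\nu^n$ now gives $\|\beta_n\nu^n\|\to0$. This proves (ii).

Finally,
\[
h(q_n|1)\le1+C_n\mathbf 1_{\{m(z)\le n+1\}},\qquad h(\alpha_n|\gamma)\le C_0Mm+C_n\mathbf 1_{U_{n+1}}.
\]
By \eqref{eq:tensor}, the expression in (iii) exceeds the one in \eqref{eq:cost-on-mu} by at most
\[
C_n\sup_tu(t)+2C_0MT\sup_t\pair m{(\nu^n_t-\mu_t)^+}.
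\]
This tends to zero by \eqref{eq:excess} and \eqref{eq:excess-mass}.
\end{proof}

\section{Coagulation with gelation}\label{sec:gel}

We now turn to the full process. We define its empirical flux and state the main results, and then prove the upper and lower bounds in turn.

\subsection{Microscopic model}

The system starts from $\bar\mu^N$, and each unordered pair of clusters $x,y$ merges into $z$ at rate $N^{-1}K(x,y,dz)$. Let $\mu^N_t$ be the empirical measure. Total mass and total charge are conserved:
\begin{equation}\label{eq:conservation}
\pair m{\mu^N_t}=\pair m{\bar\mu^N},\qquad\pair{\phi(\cdot,y)}{\mu^N_t}=\Phi^N(y).
\end{equation}

Let $\overline E=E\cup\{\infty\}$ be the one-point compactification, with $m(\infty):=\infty$, and put $Z:=[0,T]\times\overline E^{\,3}$. The empirical flux is
\[
Q^N:=\frac1{2N}\sum_{\text{mergers}}\bigl(\delta_{(t,x,y,z)}+\delta_{(t,y,x,z)}\bigr).
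\]
It belongs to the set $\Q$ of non-negative measures on $Z$ that are symmetric in $(x,y)$ and have total mass at most $M$. With the narrow topology, $\Q$ is compact and metrisable. Each $Q\in\Q$ determines a path of signed measures $\mu^Q$ on $E$ by
\begin{equation}\label{eq:balance}
\pair f{\mu^Q_t}:=\pair f{\bar\mu}+\int_{\{s\le t\}}\bigl(f(z)-f(x)-f(y)\bigr)\,dQ,\qquad f\in C_c(E).
\end{equation}

\subsection{Large deviations to Flory's equation}

For a triple $(\mu,q,\alpha)$, let $Q[\mu,q,\alpha]$ be the sum of $J[q,\mu]$ and the images of $\frac12\alpha\mu$ under the two maps $(t,x)\mapsto(t,x,\infty,\infty)$ and $(t,x)\mapsto(t,\infty,x,\infty)$. Define
\[
I(Q):=\C(\mu,q,\alpha)
\]
if $Q=Q[\mu,q,\alpha]$ for a solution with $\mu_0=\bar\mu$ and $\gamma[\mu_t]\ge0$ for all $t$, and $I(Q):=\infty$ otherwise. In the first case $\mu=\mu^Q$, and
\begin{equation}\label{eq:IasH}
I(Q)=\Ent(Q|R),\qquad R:=Q\bigl[\mu,1,\gamma[\mu]\bigr],
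\end{equation}
so that $I$ is well defined.

\begin{theo}\label{th:flux}
Assume (A1)--(A3). For every $T>0$, the flux $Q^N$ satisfies the large-deviation principle in $\Q$ with speed $N$ and good rate functional $I$.
\end{theo}

\begin{theo}\label{th:path}
Under the same assumptions, $\mu^N$ satisfies the large-deviation principle in the Skorokhod space $D([0,T];\M)$ with speed $N$ and good rate functional
\[
\mathcal I(\mu):=\inf\{I(Q):\mu^Q=\mu\}.
\]
\end{theo}

Let $\mathcal S$ be the set of solutions of Flory's equation with $\mu_0=\bar\mu$ and $\gamma[\mu_t]\ge0$.

\begin{coro}\label{cor:flory}
Every neighbourhood of every $\mu\in\mathcal S$ has probability $e^{-o(N)}$, and the complement of every neighbourhood of $\mathcal S$ has exponentially small probability. Hence $\mu^N$ concentrates exponentially fast at a single path if and only if $\mathcal S$ has exactly one element.
\end{coro}

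\begin{rem}
Assumption (A3) cannot simply be dropped. Take $K(i,j)=ij\,\mathbf 1_{\{i+j\ge3\}}$ and start from monomers. Then (A1) and (A2) hold and no merger ever occurs, yet the path \eqref{eq:example} has finite cost.
\end{rem}

\subsection{Proof of Theorem~\ref{th:flux}: the upper bound}

Fix $Q\in\Q$ and let $b$ be the left-hand side of \eqref{eq:UB}. We may assume that $b>-\infty$. Choose a subsequence of $N$ and radii $r_N\to0$ such that $N^{-1}\log\P(Q^N\in B_{r_N}(Q))\to b$. Consider any choice of trajectories in these events, so that $Q^N\to Q$.

\emph{The limit path.} Write $\mu:=\mu^Q$. We have $\mu^N_t\to\mu_t$ for $t=T$ and for all $t$ that are not atoms of the time marginal of $Q$. By \eqref{eq:conservation}, Fatou's lemma and right-continuity, $\mu_t\in\M$ and $\gamma[\mu_t]\ge0$ for all $t$. So $R$ in \eqref{eq:IasH} is a finite non-negative measure.

\emph{Mergers of two large clusters are rare.} The sum $\sum_i(m(x_i)/L-1)^+$ over all clusters lies in $[0,NM/L]$ and never decreases. It increases by one when two clusters of mass above $L$ merge. Hence $Q^N$, and therefore $Q$, gives mass at most $M/L$ to the open set $\{m(x)>L,\ m(y)>L\}$. Thus $Q$ is concentrated on $Z^\circ:=Z\setminus\{x=y=\infty\}$, and so is $R$.

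\emph{Convergence of the compensator.} The compensator of $Q^N$ is
\[
R^N=\frac1{2N^2}\sum_{i\ne j}\delta_{x_i(t)}(dx)\,\delta_{x_j(t)}(dy)\,K(x,y,dz)\,dt.
\]
We claim that $\pair f{R^N}\to\pair fR$ for $f\in C_c(Z^\circ)$. By a partition of unity and symmetry we may assume that $f$ is supported in $\{x\in E_L\}$. The function
\[
F(t,x,y):=\int f(t,x,y,z)\,K(x,y,dz)-f(t,x,\infty,\infty)\,\phi(y,x)
\]
is continuous. By (A1), (A2) and the uniform continuity of $f$, we have $F/m(y)\to0$ as $m(y)\to\infty$, uniformly in $(t,x)$. By \eqref{eq:conservation},
\[
2\pair f{R^N}=\int_0^T\Bigl[\iint F\,d\mu^N_t\,d\mu^N_t+\int f(t,x,\infty,\infty)\,\Phi^N(x)\,\mu^N_t(dx)\Bigr]dt+O(1/N),
\]
where the error comes from the terms $i=j$. The right-hand side converges to the same expression with $\mu$ and $\Phi$, which equals $2\pair fR$. This proves the claim.

\emph{Conclusion.} For symmetric $f\in C_c(Z^\circ)$, the random variable
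\[
\exp\bigl(N\pair f{Q^N}-N\pair{e^f-1}{R^N}\bigr)
\]
has expectation one. The convergence above holds for every choice of trajectories, and hence uniformly on the events $\{Q^N\in B_{r_N}(Q)\}$. Therefore $b\le-\pair fQ+\pair{e^f-1}R$.

Since $Q$ and $R$ are symmetric, symmetric test functions suffice in \eqref{eq:dual}, and so $b\le-\Ent(Q|R)$. In particular $Q\ll R$. Then $Q=Q[\mu,q,\alpha]$ for some $q$ and $\alpha$, and \eqref{eq:balance} says that this triple is a solution starting from $\bar\mu$. By \eqref{eq:IasH}, we have proved \eqref{eq:UB}.

\subsection{Proof of Theorem~\ref{th:flux}: the lower bound}

We first treat systems that contain a seed of gel from the start.

\begin{prop}\label{prop:seeded}
Let $(\mu,q,\alpha)$ be as in Theorem~\ref{th:prune}, with $\eps<1$. Start the coagulation process from configurations of total mass at most $NM$ and total charge $N\Phi^N$, which consist of
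\begin{itemize}
\item clusters whose empirical measures $\nu^N_0$ satisfy $\nu^N_0\to\mu_0$ and $\pair m{\nu^N_0}\to\pair m{\mu_0}$, and
\item one more cluster $x_*^N$, with $N^{-1}\phi(x_*^N,\cdot)\to\eps\Phi$ locally uniformly.
\end{itemize}
If $\phi\equiv0$, the extra cluster may be omitted. Then for every neighbourhood $O$ of $Q:=Q[\mu,q,\alpha]$,
\[
\liminf_{N\to\infty}\frac1N\log\P(Q^N\in O)\ge-\C(\mu,q,\alpha).
\]
\end{prop}

\begin{proof}
Take $\nu^n,q_n,\alpha_n,\beta_n$ from Theorem~\ref{th:prune}, and put $d_n:=\|\beta_n\nu^n\|$, so that $d_n\to0$. We let $N\to\infty$ first, with $n$ fixed.

\textbf{Step I -- Normal and dark matter.} Initially $x_*^N$ is dark and all other clusters are normal. A normal cluster $x$ decays at rate $\beta_n(t,x)$, which means that it becomes dark and keeps its type. The product of a merger is normal if both partners are normal, and dark otherwise. The labels do not influence the coagulation, so we may regard $\P$ as the law of the labelled system.

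Let $\nu^N_t$ and $\sigma^N_t$ be the empirical measures of the normal and dark clusters. The dark matter absorbs a normal cluster $x$ at rate
\[
\Gamma^N_t(x):=\int\Kb(y,x)\,\sigma^N_t(dy).
\]
The cluster that contains the seed is dark, and its charge never decreases. By \eqref{eq:Kphi},
\[
\Gamma^N_t(x)\ge N^{-1}\phi(x_*^N,x)-\delta M-C_{L,\delta}/N\qquad\text{for }x\in E_L.
\]
Hence, for large $N$,
\begin{equation}\label{eq:Gamma-lower}
\Gamma^N_t(x)\ge\tfrac\eps2\Phi(x)\qquad\text{on the support of }\alpha_n.
\end{equation}

Define $\tilde\P$ by multiplying the rates by the following bounded factors:
\begin{center}
\begin{tabular}{ll}
merger of two normal clusters: & $q_n(t,x,y,z)$,\\
merger of a normal cluster $x$ with a dark cluster: & $\alpha_n(t,x)/\Gamma^N_t(x)$,\\
merger of two dark clusters, and decay: & $1$.
\end{tabular}
\end{center}
The second factor is zero where $\alpha_n=0$. Under $\tilde\P$ each normal cluster is absorbed at rate exactly $\alpha_n$, so the normal clusters form the system of Lemma~\ref{lem:LLN}. In particular $\nu^N\to\nu^n$.

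Let $ND^N$ be one plus the number of decays in $[0,T]$. Then $\|\sigma^N_t\|\le D^N$, and $D^N\to d_n$ in $\tilde\P$-probability.

\textbf{Step II -- The flux.} Mergers of two dark clusters contribute at most $D^N$ to $\|Q^N\|$.

Consider the sum of $(L+1-m(y))^+$ over all dark clusters $y$. It starts at a value of at most $L$, increases by at most $L$ at a decay, and does not increase otherwise. It drops by at least one when a dark cluster in $E_L$ absorbs a normal cluster. Such absorptions therefore contribute at most $LD^N$ to $\|Q^N\|$. In all other absorptions, both the dark partner and the product lie outside $E_L$.

For symmetric $f\in C(Z)$ let $w_f(L)$ be the supremum of $|f(t,x,y,z)-f(t,x,\infty,\infty)|$ over all $t,x$ and all $y,z\notin E_L$. Then $w_f(L)\to0$ as $L\to\infty$. By Lemma~\ref{lem:LLN},
\[
\bigl|\pair f{Q^N}-\pair f{Q[\nu^n,q_n,\alpha_n]}\bigr|\le Mw_f(L)+2\|f\|_\infty(L+1)d_n+o(1)
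\]
in $\tilde\P$-probability. By Theorem~\ref{th:prune}(ii), $Q[\nu^n,q_n,\alpha_n]\to Q$ and $d_n\to0$. Choosing first $L$ and then $n$ large, we see that
\begin{equation}\label{eq:concentration}
\lim_{N\to\infty}\tilde\P(Q^N\in O)=1\qquad\text{for all sufficiently large }n.
\end{equation}

\textbf{Step III -- The dark matter acts as the gel.} By conservation of charge,
\[
\pair{\phi(\cdot,x)}{\sigma^N_t}=\Phi^N(x)-\pair{\phi(\cdot,x)}{\nu^N_t}.
\]
By Lemma~\ref{lem:LLN} this converges to $\gamma[\nu^n_t](x)$, uniformly in $t$ and locally uniformly in $x$. Integrating \eqref{eq:Kphi} against $\sigma^N_t$ gives
\begin{equation}\label{eq:Gamma-close}
\sup_{x\in E_L}|\Gamma^N_t(x)-\gamma_t(x)|\le e^n_L(t)+o(1)
\end{equation}
in $\tilde\P$-probability, uniformly in $t$, where
\[
e^n_L(t):=\inf_{\delta>0}\bigl(\delta M+C_{L,\delta}\,d_n\bigr)+C_0L\,\pair m{|\nu^n_t-\mu_t|}.
\]
For each $L$, Theorem~\ref{th:prune} shows that $e^n_L\to0$ in $L^1(0,T)$ as $n\to\infty$.

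\textbf{Step IV -- The cost.} By \eqref{eq:girsanov}, after adding the non-negative diagonal terms,
\[
\frac1N\Ent(\tilde\P|\P)\le\tilde\E\Bigl[\int h(q_n|1)\,dJ[1,\nu^N]+\int h(\alpha_n|\Gamma^N)\,d\nu^N\Bigr].
\]
We split the second integrand as
\begin{equation}\label{eq:split}
h(\alpha_n|\Gamma^N)\le h(\alpha_n|\gamma)+|\Gamma^N-\gamma|+\alpha_n\log^+\frac\gamma{\Gamma^N}.
\end{equation}
For each $t$, the functions $\int h(q_n|1)\,K(x,y,dz)$ and $h(\alpha_n|\gamma_t)$ are continuous, and they are bounded by multiples of $m(x)m(y)$ and $m(x)$. By Lemma~\ref{lem:LLN} and bounded convergence, their contributions converge as $N\to\infty$ to the expression in Theorem~\ref{th:prune}(iii). It remains to estimate the last two terms of \eqref{eq:split}.

Both $\Gamma^N$ and $\gamma$ lie between $0$ and $C_0Mm$. By \eqref{eq:Gamma-close},
\[
\limsup_{N\to\infty}\tilde\E\int|\Gamma^N-\gamma|\,d\nu^N\le M\int_0^Te^n_L\,dt+C_0M\int_{\{m\ge L\}}m\,d\nu^n.
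\]
By Theorem~\ref{th:prune}(i), the right-hand side tends to zero if we let $n\to\infty$ and then $L\to\infty$.

On the support of $\alpha_n$, \eqref{eq:Gamma-lower} and $\gamma\le\Phi$ give $\log^+(\gamma/\Gamma^N)\le\log(2/\eps)$. If in addition $x\in U_L$, see \eqref{eq:Un}, then $\log^+(\gamma/\Gamma^N)\le2L|\Gamma^N-\gamma|/\eps$. Hence
\[
\limsup_{N\to\infty}\tilde\E\int\alpha_n\log^+\frac\gamma{\Gamma^N}\,d\nu^N\le\int\Bigl[\min\Bigl(\log\frac2\eps,\frac{2Le^n_L(t)}\eps\Bigr)+\mathbf 1_{E\setminus U_L}\log\frac2\eps\Bigr]\alpha_n\,d\nu^n.
\]
The bracket is bounded, and $\alpha_n\nu^n\to\alpha\mu$ in total variation. As $n\to\infty$, the right-hand side therefore tends to $\log(2/\eps)\int_{\{x\notin U_L\}}\alpha\,d\mu$. This vanishes as $L\to\infty$, because $\alpha\mu$ is concentrated on $\{\Phi>0\}$.

Altogether,
\[
\limsup_{n\to\infty}\limsup_{N\to\infty}\frac1N\Ent(\tilde\P|\P)\le\C(\mu,q,\alpha).
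\]
The proposition follows from \eqref{eq:entineq} and \eqref{eq:concentration}.
\end{proof}

If $\phi\equiv0$, then $\Phi\equiv0$ and Proposition~\ref{prop:seeded} is already \eqref{eq:LB}. From now on $\phi\not\equiv0$, and the seed has to be created.

Fix $\eps\in(0,\frac12)$. Choose a subset $S$ of the initial clusters whose empirical measure converges narrowly to $\eps\bar\mu$. Such subsets exist, as one sees by selecting clusters independently with probability $\eps$. By uniform integrability, the mass and charge of $S$, divided by $N$, converge to $\eps\pair m{\bar\mu}$ and $\eps\Phi$.

\begin{lem}\label{lem:seed}
Let $\mathcal A_\eps$ be the event that during $[0,\eps]$ the clusters of $S$ merge into a single cluster and nothing else happens. There is a constant $C$, independent of $\eps$, such that
\[
\liminf_{N\to\infty}\frac1N\log\P(\mathcal A_\eps)\ge-C\eps\log\frac1\eps.
\]
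\end{lem}

\begin{proof}
Let $s$ be the number of clusters in $S$, so that $s/N\to\eps\|\bar\mu\|$. For large $N$ their total mass is at most $2\eps MN$. When $k\ge2$ clusters remain of $S$, more than $k/2$ of them have mass at most $4\eps MN/k$. These form at least $k^2/16$ pairs. By (A3), the rate of a merger within $S$ is then at least
\[
r_k:=\frac{k^2}{16N}\exp\bigl(-C_0(8\eps MN/k)^\theta\bigr).
\]
The total jump rate never exceeds $C_0M^2N$. Integrating over the $s-1$ ordered jump times,
\[
\P(\mathcal A_\eps)\ge e^{-C_0M^2N\eps}\frac{\eps^{s-1}}{(s-1)!}\prod_{k=2}^sr_k
\ge\Bigl(\frac{\eps s}{16eN}\Bigr)^s\exp\Bigl(-C_0M^2N\eps-\frac{C_0(8\eps MN)^\theta s^{1-\theta}}{1-\theta}\Bigr).
\]
This gives the claim.
\end{proof}

Now let $Q=Q[\mu,q,\alpha]$ with $I(Q)<\infty$, and put $\kappa:=1-\eps$. The triple $(\kappa\mu,q/\kappa,\alpha)$ is a solution with flux $\kappa Q$, and
\[
\gamma[\kappa\mu_t]=\kappa\gamma[\mu_t]+\eps\Phi\ge\eps\Phi.
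\]
We use the elementary relations
\[
\kappa\,h(q/\kappa|1)=h(q|\kappa),\qquad h(a|\kappa b)\le h(a|b)-a\log\kappa,\qquad h(a|b+c)\le h(a|b)+c.
\]
Together with $\|Q\|\le M$ they give
\begin{equation}\label{eq:thinned}
\C(\kappa\mu,q/\kappa,\alpha)\le I(Q)-M\log\kappa+\eps\,C_0M^2T.
\end{equation}

On $\mathcal A_\eps$, the configuration at time $\eps$ satisfies the hypotheses of Proposition~\ref{prop:seeded} for this triple. The type of the seed may be random, but its mass and charge are not. As the proposition holds for every sequence of initial configurations, its conclusion is uniform in this type.

Let $Q'$ be the flux during $[\eps,T+\eps]$, translated back to $[0,T]$. On $\mathcal A_\eps$, the flux $Q^N$ is obtained by shifting $Q'$ forward by $\eps$, restricting to $[0,T]$, and adding a measure of mass at most $2\eps M$. Let $O$ be a neighbourhood of $Q$. Since $Q$ gives no mass to $\{t=T\}$, there is an $r>0$ such that, for all small $\eps$, the conditions $\mathcal A_\eps$ and $Q'\in B_r(Q)$ imply $Q^N\in O$. For small $\eps$ we also have $\kappa Q\in B_r(Q)$.

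The Markov property, Lemma~\ref{lem:seed} and Proposition~\ref{prop:seeded} now yield
\[
\liminf_{N\to\infty}\frac1N\log\P(Q^N\in O)\ge-C\eps\log\frac1\eps-\C(\kappa\mu,q/\kappa,\alpha).
\]
Letting $\eps\to0$ and using \eqref{eq:thinned}, we obtain \eqref{eq:LB}. By Section~\ref{sec:ldp}, Theorem~\ref{th:flux} follows.\qed

\subsection{Proof of Theorem~\ref{th:path} and Corollary~\ref{cor:flory}}

Suppose that the fluxes of a sequence of trajectories converge to some $Q$ with $I(Q)<\infty$. The time marginal of $Q$ has no atoms. The integral in \eqref{eq:balance} is a difference of monotone functions of $t$, and each of them converges pointwise to a continuous limit, hence uniformly. Thus $\mu^N\to\mu^Q$ uniformly in time. For the same reason $Q\mapsto\mu^Q$ is continuous on the sublevel sets of $I$, so $\mathcal I$ is a good rate functional.

If $I(Q)<\infty$ and $V$ is an open set containing $\mu^Q$, there is therefore a neighbourhood $O$ of $Q$ such that, for large $N$, $Q^N\in O$ implies $\mu^N\in V$. This gives the lower bound.

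For a closed set $V$, let $V'\subset\Q$ be the compact set of limit points, as $N\to\infty$, of fluxes of trajectories with $\mu^N\in V$. Every neighbourhood of $V'$ contains all these fluxes for large $N$. By Theorem~\ref{th:flux},
\[
\limsup_{N\to\infty}\frac1N\log\P(\mu^N\in V)\le-\inf_{V'}I.
\]
Each $Q\in V'$ with $I(Q)<\infty$ has $\mu^Q\in V$. This gives the upper bound.

Finally, $I(Q)=0$ holds exactly when $Q=Q[\mu,1,\gamma[\mu]]$ for some $\mu\in\mathcal S$. So $\mathcal S$ is the zero set of $\mathcal I$, and Corollary~\ref{cor:flory} follows.\qed

\section{Discussion}\label{sec:discussion}

In \cite{PRV}, dark matter served to write a non-conservative equation in conservative form. Here it also serves as a free control, which replaces the uniqueness that the tilted Flory equation lacks. The resulting rate functional has two features worth noting.
\begin{itemize}
\item It contains no term for mergers inside the gel, although for the multiplicative kernel their total rate can be of order $N$. The finite clusters see only the total charge of the gel, and these mergers conserve it. They can therefore be left to occur at their natural rates.
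\item It does not distinguish between solutions of Flory's equation. If there are several, the particle system may select one of them in probability, but by Corollary~\ref{cor:flory} it cannot do so at exponential speed. We make no claim about uniqueness itself.
\end{itemize}

The assumptions exclude kernels that grow faster than linearly in one variable, for which gelation can be instantaneous. They also exclude kernels that oscillate at infinity, for which the gel is not described by a conserved charge. We have not tried to match the hypotheses of \cite{ShiSun} in every detail. Our principle has speed $N$ and concerns the finite clusters and their fluxes; it does not resolve the sizes of the individual clusters in the gel, as \cite{AKP} does at a fixed time.

The proof of Theorem~\ref{th:prune} rests on \eqref{eq:triangular}: clusters are built only from lighter ones. With fragmentation, an omitted merger would also deprive lighter clusters of their source, and the induction would break down. We leave this case open.

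\appendix
\section{The law of large numbers}

We prove Lemma~\ref{lem:LLN} by the usual martingale argument; compare \cite{Norris99}.

Choose $L$ such that $q=0$ for $m(z)\ge L$. No cluster outside $E_L$ is ever created. The uniform integrability of $m$ is therefore inherited from the initial data.

For bounded continuous $f$, the function $\int(f(z)-f(x)-f(y))\,q\,K(x,y,dz)$ is bounded and continuous in $(t,x,y)$. The process $\pair f{\nu^N_t}$ equals the integrated form of \eqref{eq:controlled}, with $\alpha+\beta$ in place of $\alpha$, up to two errors. One is a diagonal term of order $1/N$. The other is a martingale with variance of order $1/N$, since the jumps are of order $1/N$ and the total rate is of order $N$.

The drift is bounded and $\M$ is compact. Hence $\nu^N$ is tight, and every limit point is a continuous solution starting from $\nu_0$. Two such solutions satisfy
\[
\|\nu_t-\nu'_t\|\le C\int_0^t\|\nu_s-\nu'_s\|\,ds,
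\]
and so they coincide. Thus $\nu^N\to\nu$ uniformly in time, in probability.

Finally, test each of the three empirical measures of events against a bounded continuous function. The result differs from its compensator by a martingale with variance of order $1/N$. The compensators converge to the corresponding integrals against $J[q,\nu]$, $\alpha\nu$ and $\beta\nu$.\qed

\end{document}
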